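\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Hb}{\overline{\mathbb{H}}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Conformally natural extensions]{Conformally natural homeomorphic extensions do not exist in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quasiconformal maps of the circle and of the $2$-sphere extend to homeomorphisms of hyperbolic space in a conformally natural way, and vector fields have a natural extension in every dimension. We prove that quasiconformal maps of $\Sp^d$ have no conformally natural homeomorphic extension when $d\geq5$, even if a bounded error in naturality is allowed. For general homeomorphisms the same holds when $d\geq4$.

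More precisely, for $d\geq5$ we construct a bi-Lipschitz map of $\Sp^d$ which commutes with a Kleinian group and has no injective equivariant continuous extension. We also obtain a uniformly quasiconformal action on $\Sp^6$ with no uniformly quasiconformal extension to the ball.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper has three aims:
\begin{enumerate}
\item Decide whether the extension theorems of Douady--Earle and Reimann have an analogue in high dimensions. We show that no rule extends the quasiconformal maps of $\Sp^d$, $d\geq5$, to homeomorphisms of hyperbolic space in a \emph{conformally natural} way.
\item Answer the corresponding question for a single map \emph{compatible with a Kleinian group}. The answer is negative for an infinite dihedral group and for many non-elementary groups.
\item Show that a \emph{uniformly quasiconformal group} of the sphere need not extend to such a group of the ball.
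\end{enumerate}

\subsection{Motivation from infinitesimal Teichm\"uller theory}
We write $\Hy=\Hy^{d+1}$ for hyperbolic space and $\Hb=\Hy\cup\Sp^d$ for its compactification. Isometries of $\Hy$, of either orientation, are identified with M\"obius transformations of $\Sp^d$.

\begin{defi}
An \emph{extension operator} on a class of homeomorphisms of $\Sp^d$ assigns to each map $f$ of the class a homeomorphism $E(f)$ of $\Hb$ which equals $f$ on $\Sp^d$. It is \emph{conformally natural} if
$$E(A\circ f\circ B)=A\circ E(f)\circ B$$
for all $f$ and all M\"obius transformations $A,B$. It is \emph{natural up to bounded error} if the hyperbolic distance between the two sides is bounded on $\Hy$ by a constant independent of $f$, $A$ and $B$.
\end{defi}

The infinitesimal problem has a complete answer. In every dimension there is a conformally natural continuous linear operator $L_0$ extending vector fields from $\Sp^d$ to $\Hy$, and Earle \cite{Ear} proved that it is unique. For $d=1$, Diaf \cite{Dia} identified $L_0$ with the Gauss map of mean surfaces in Half-Pipe space. He thereby exhibited it as the infinitesimal form of the minimal Lagrangian extension, as well as of the Douady--Earle extension. One would like to know whether $L_0$ always has a nonlinear counterpart with values in homeomorphisms.

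For $d=1$ there are several. The barycentric extension of Douady and Earle \cite{DE} applies to all homeomorphisms. The minimal Lagrangian extension of Bonsante and Schlenker \cite{BS} and the harmonic extension of Markovic \cite{Mar17} apply to quasisymmetric maps; see \cite{DMSST,DMM} for recent work on them. For $d=2$, Reimann \cite{Rei} extended quasiconformal maps by integrating $L_0$ along a path of Beltrami coefficients; see also \cite[Appendix B]{McM}.

For $d\geq3$, each of the two requirements has been met separately. Tukia and V\"ais\"al\"a \cite{TV} extended every quasiconformal map to a quasiconformal homeomorphism, by a construction which is not natural. The barycentric extension and the harmonic extension \cite{LM,BH} are natural. The barycentric extension is a homeomorphism when the dilatation is close to $1$, but not for all boundary maps \cite[\S11]{DE}. The problem of meeting both requirements comes from the papers of Tukia \cite{Tuk85} and Douady--Earle \cite{DE}. To our knowledge it has been open in every dimension $d\geq3$.

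\subsection{Non-existence of natural extensions}
Our main result rules out all constructions at once. It assumes no continuity of $E$, and no regularity of $E(f)$.

\begin{theorem}\label{thm:main}
For $d\geq5$, no extension operator on the quasiconformal homeomorphisms of $\Sp^d$ is conformally natural, or even natural up to bounded error. For $d=4$, the same holds for extension operators on all homeomorphisms of $\Sp^4$.
\end{theorem}

\subsection{Maps compatible with a Kleinian group}
If $f$ commutes with a group of M\"obius transformations, so does its natural extension. Tukia's \emph{equivariant extension problem} asks whether a quasiconformal conjugacy between two discrete M\"obius groups always extends to a quasiconformal conjugacy on $\Hy$. It does for $d=1,2$ \cite{Tuk85,DE,Rei}. We show that for $d\geq 5$ there may be no topological extension at all.

\begin{theorem}\label{thm:dihedral}
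Let $d\geq4$ and $L>0$. There are M\"obius involutions $a,b$, generating a discrete infinite dihedral group $\Gamma$, and an orientation-preserving homeomorphism $f$ of $\Sp^d$ commuting with $\Gamma$, such that:
\begin{enumerate}
\item Every continuous extension $F:\Hb\to\Hb$ of $f$ which commutes with $\Gamma$ takes the same value at two points of $\Hy$ lying at distance at least $2L$.
\item Every homeomorphism $F$ of $\Hb$ extending $f$ satisfies
$$\max_{\gamma\in\{a,b\}}\ \sup_{\xi\in\Hy}\ \dist\big(F(\gamma\xi),\gamma F(\xi)\big)\geq L.$$
\end{enumerate}
Moreover,
\begin{enumerate}
\item[(i)] If $d\geq5$, then $f$ is bi-Lipschitz, and it is a smooth diffeomorphism away from two points.
\item[(ii)] If $d\geq7$, then $a$ and $b$ can be chosen to preserve the orientation.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} follows at once. If $E$ were natural up to an error $C$, we would take $L>C$. Since $f=afa=bfb$, the map $F=E(f)$ would contradict (2). By (ii), for $d\geq7$ it does not help to require naturality only under orientation-preserving transformations.

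The phenomenon is not confined to elementary groups.

\begin{theorem}\label{thm:free}
Let $d\geq5$ and let $\Gamma_0$ be a discrete M\"obius group with non-empty domain of discontinuity. There is a discrete group $\Gamma'\cong\Gamma*\Gamma_0$, generated by $\Gamma$ and a conjugate of $\Gamma_0$, and a quasiconformal homeomorphism of $\Sp^d$ which commutes with $\Gamma'$ and satisfies (1) and (2) of Theorem \ref{thm:dihedral}.
\end{theorem}

\subsection{Uniformly quasiconformal groups}
An action is \emph{uniformly quasiconformal} if all its elements are $K$-quasiconformal for a single $K$. On $\Sp^1$ and $\Sp^2$ such actions are quasiconformally conjugate to M\"obius actions \cite{Mar06,Sul}, so they extend to the ball. In higher dimensions they need not be conjugate to M\"obius actions \cite{Tuk81,FS}, but one may still ask for an extension.

\begin{theorem}\label{thm:group}
There is a uniformly quasiconformal action of the infinite dihedral group on $\Sp^6$ with the following property. Every extension to an action by homeomorphisms of the closed $7$-ball has a fixed point in the open ball, and no such extension is uniformly quasiconformal.
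\end{theorem}

\subsection{Outline of the proof}
The fixed sets $P$ and $Q$ of $a$ and $b$ are disjoint totally geodesic subspaces of dimension $p$ and codimension $j+1$. An injective equivariant extension must preserve both $P$ and the complement of $Q$, and this complement is homotopy equivalent to $\Sp^j$. We measure by a class $\lambda(f)\in\pi_p(\Sp^j)$ how $f$ wraps a disc spanning $\partial P$ around $\partial Q$. If the extension exists, then $\lambda(f)=0$.

To make $\lambda(f)$ non-zero, we twist $\Sp^d$ along a $j$-sphere which links both $\partial P$ and $\partial Q$. The twist can be made equivariant provided this sphere misses all its translates, and there is room for that when $p>j$. The case $j=2$, $p=3$ uses the Hopf map and gives $d=5$. For $d=4$ we first construct the map after a connected sum with $\Sp^2\times\Sp^2$, and then remove this summand with Freedman's $s$-cobordism theorem.

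The topological ingredients are classical. Twists along framed spheres go back to Milnor \cite{Mil}, and $\lambda$ is a version of the linking class of two spheres \cite{Hae}. The diffeomorphisms of Lemma \ref{lem:push} are those of Wall \cite{Wal} and Cappell--Shaneson \cite{CS}, and their conversion to homeomorphisms follows ideas of Kreck and Quinn \cite{Qui}. Dihedral subgroups and linked fixed sets are known sources of counterexamples to equivariant topological rigidity \cite{CDK,Wei}. The point here is to produce such an obstruction from a boundary map of the standard isometric action.

\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes the notation. Section \ref{sec:link} introduces $\lambda$ and proves that it obstructs extension. In Section \ref{sec:twist} we prove Theorem \ref{thm:dihedral} for $d\geq5$, and Theorem \ref{thm:free}. Section \ref{sec:four} treats $d=4$. In Section \ref{sec:group} we prove Theorem \ref{thm:group} and list the cases left open.

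\section{Preliminaries}\label{sec:prelim}

\subsection{Quasiconformal maps}
We use three standard facts from \cite{Vai}.
\begin{enumerate}
\item[(Q1)] The $K$-quasiconformal homeomorphisms of a sphere fixing three given points form a compact family for uniform convergence.
\item[(Q2)] A homeomorphism of a sphere which is $K$-quasiconformal off a round hypersphere is $K$-quasiconformal.
\item[(Q3)] The $K$-quasiconformal self-maps of a ball fixing a given interior point are equicontinuous on the closed ball.
\end{enumerate}

\subsection{The dihedral group}\label{sec:coord}
Fix $L>0$ and write $d=p+j$ with $p,j\geq2$. In the upper half-space model, a point of $\Hb\setminus\{0,\infty\}$ has a unique expression
$$e^{Lt}\big(w,\sqrt{1-|w|^2}\big),\qquad t\in\R,\quad w\in\R^d,\quad |w|\leq1.$$
The function $Lt$ is the logarithm of the Euclidean norm, so it is $1$-Lipschitz for the hyperbolic metric. The set $\Omega=\Sp^d\setminus\{0,\infty\}$ is given by $|w|=1$. Put
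$$w=(x,y)\in\R^p\times\R^j,\qquad z=(y,t)\in\R^{j+1},\qquad n=(0,1)\in\R^j\times\R,$$
and use $(x,z)$ as coordinates. We define
$$a(x,z)=(x,-z),\qquad b(x,z)=(x,2n-z).$$
Each of these maps is an inversion composed with $y\mapsto-y$. Thus $a$ and $b$ are isometric involutions exchanging $0$ and $\infty$, and they preserve the orientation when $j$ is odd. The product $ba$ is the dilation by $e^{2L}$. The group $\Gamma=\langle a,b\rangle$ is discrete and consists of the maps
$$(x,z)\mapsto(x,\pm z+2mn),\qquad m\in\Z.$$
The fixed sets of $a$ and $b$ in $\Hb$ are
$$P=\{z=0\},\qquad Q=\{z=n\}.$$
Each is the closure of a totally geodesic $\Hy^p$, and $a,b$ are the geodesic reflections in them. We put $\partial P=P\cap\Sp^d$, $\partial Q=Q\cap\Sp^d$ and $Y=\Sp^d\setminus\partial Q$.

The normal exponential map identifies $\Hb\setminus Q$ with $\Hy^p\times\Sp^j\times(0,+\infty]$, where the last coordinate is the distance to $Q$. Hence, for every $r\geq0$, the set
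\begin{equation}\label{eq:Vr}
V_r=\Hy^p\times\Sp^j\times(r,+\infty]
\end{equation}
deformation retracts onto $Y\cong\Hy^p\times\Sp^j$. We define
$$\pi:\Hb\setminus Q\to\Sp^j,\qquad \pi(x,z)=\frac{z-n}{|z-n|},\qquad \pi(0)=-n,\quad\pi(\infty)=n.$$
Since $y$ is bounded, $\pi$ is continuous. It has degree $\pm1$ on a small meridian sphere of $\partial Q$, so it restricts to a homotopy equivalence $Y\to\Sp^j$. It sends $P$ to $-n$, and it sends $\{t<1\}$ into the open hemisphere $\Sp^j_-$ centred at $-n$.

\subsection{Homotopy groups}
Fix a self-map of $\Sp^j$, homotopic to the identity, which collapses $\Sp^j_-$ to $-n$. After composition with it, a map $g$ from an oriented $p$-disc to $\Sp^j$ which sends the boundary into $\Sp^j_-$ defines a class $[g]\in\pi_p(\Sp^j)$. This class is invariant under homotopies which keep the boundary in $\Sp^j_-$. We also have the following rule.
\begin{enumerate}
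\item[(H)] Suppose that a map from a $p$-disc or a $p$-sphere sends the complement of the interior of a smooth $p$-disc $D_0$ into $\Sp^j_-$. Then its class is, up to sign, the class of its restriction to $D_0$.
\end{enumerate}

\begin{theorem}[Ivanov--Mikhailov--Wu \cite{IMW}]\label{thm:IMW}
The group $\pi_p(\Sp^2)$ is non-zero for every $p\geq2$.
\end{theorem}

For $p\geq3$ the Hopf fibration induces an isomorphism $\pi_p(\Sp^3)\to\pi_p(\Sp^2)$. So $\pi_p(\Sp^3)\neq0$ for all $p\geq3$.

\section{The linking class of a boundary map}\label{sec:link}
In this section we set up the obstruction. Consider the closed half-ball
$$W=\{t=0,\ y=(y_1,0,\dots,0),\ y_1\geq0\}\subset\Hb.$$
It has dimension $p+1$ and is disjoint from $Q$. Its boundary is the $p$-sphere $P\cup D$, where $D=W\cap\Sp^d$ is a $p$-disc with boundary $\partial P$.

\begin{defi}
Let $f$ be a homeomorphism of $\Sp^d$ which preserves $\partial P$ and $\partial Q$. Its \emph{linking class} is
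$$\lambda(f)=[\pi\circ f|_D]\in\pi_p(\Sp^j).$$
\end{defi}

The definition applies to every homeomorphism which commutes with $a$ and $b$.

\begin{prop}\label{prop:obstruction}
If $\lambda(f)\neq0$, then $f$ satisfies (1) and (2) of Theorem \ref{thm:dihedral}.
\end{prop}

\begin{proof}
Let $F:\Hb\to\Hb$ be a continuous extension of $f$ with $F(P)\subset\{t<1\}$. Then $F(\partial W)$ misses $Q$, and $\pi\circ F$ sends $P$ into $\Sp^j_-$. By (H),
\begin{equation}\label{eq:essential}
\pi\circ F|_{\partial W}\ \text{ is not null-homotopic.}
\end{equation}

To prove (1), assume that $F$ commutes with $a$ and $b$. Then $F(P)\subset P$, so \eqref{eq:essential} holds. Therefore some point $\xi\in W$ satisfies $F(\xi)\in Q$. As $f(D)$ misses $Q$, this point lies in $\Hy$. We have
$$F(b\xi)=bF(\xi)=F(\xi).$$
Since $t(\xi)=0$ and $t(b\xi)=2$, the points $\xi$ and $b\xi$ are at distance at least $2L$.

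To prove (2), assume that $F$ is a homeomorphism for which the maximum in (2) is $2r<L$. For $\xi\in P\cap\Hy$,
$$2\dist(F(\xi),P)=\dist(F(\xi),aF(\xi))=\dist(F(a\xi),aF(\xi))\leq2r.$$
So $F(P)\subset\{|t|<1/2\}$, and \eqref{eq:essential} holds. In the same way $F(Q)$ is disjoint from the set $V_r$ of \eqref{eq:Vr}. The complement of $V_r$ lies in $\{|t-1|<1/2\}$, and $F(D)\subset Y$. Hence
$$F(\partial W)\subset V_r\subset\Hb\setminus F(Q).$$
The space $\Hb\setminus F(Q)=F(V_0)$ deformation retracts onto $f(Y)=Y$, and so does $V_r$. The second inclusion above is therefore a homotopy equivalence. Now $F(W)$ misses $F(Q)$, so $F|_{\partial W}$ is null-homotopic in $\Hb\setminus F(Q)$, and hence in $V_r$. Composing with $\pi$ contradicts \eqref{eq:essential}.
\end{proof}

\section{Equivariant twists}\label{sec:twist}
We now construct a quasiconformal map with non-zero linking class. Throughout this section,
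$$j\in\{2,3\}\qquad\text{and}\qquad p=d-j\geq j+1.$$
The choice $j=2$ is available for $d\geq5$, and the choice $j=3$ for $d\geq7$.

\subsection{A tube disjoint from its translates}
On the $\Gamma$-invariant open set $\Omega\cap\{x_p>0\}$ we use the coordinates $(u,z)$, where $u=(x_1,\dots,x_{p-1})$. They range over $|u|^2+|y|^2<1$, and $\Gamma$ acts trivially on $u$. Since $j\leq p-1$, we may regard $\R^j$ as a subspace of $\R^{p-1}$. Let
$$\Delta=\{(v,s)\in\R^{p-1}\times\R\mid |v|^2+s^2\leq(1/20)^2\},$$
and define $\Phi:\Delta\times\Sp^j\to\Omega$ by
\begin{equation}\label{eq:tube}
\Phi(v,s,\omega)=(u,z),\qquad z=(y,t)=\tfrac12n+\big(\tfrac35+s\big)\omega,\qquad u=y+v.
\end{equation}
We have $|y|\leq0.65$ and $|u|\leq0.7$, so this point lies in the chart. The coordinate $z$ determines $(s,\omega)$, and then $u$ determines $v$. Thus $\Phi$ is a smooth embedding of codimension zero. Let $N$ be its image.

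\begin{lemma}\label{lem:disjoint}
The sets $\gamma N$, $\gamma\in\Gamma$, are pairwise disjoint. In particular, they miss $\partial P$ and $\partial Q$.
\end{lemma}

\begin{proof}
Index the elements of $\Gamma$ as $\gamma_k$, $k\in\Z$, where $\gamma_k$ sends $z=\frac12n$ to $z=(k+\frac12)n$. Thus $\gamma_0=1$, $\gamma_{-1}=a$, $\gamma_1=b$, and $\gamma_k$ multiplies $y$ by $(-1)^k$. On $\gamma_kN$ we have
\begin{equation}\label{eq:shell}
0.55\leq\big|z-(k+\tfrac12)n\big|\leq0.65,\qquad |u-(-1)^ky|\leq0.05.
\end{equation}
For $|k|\geq2$ the first condition shows that $\gamma_kN$ misses $N$.

Suppose that $k=\pm1$ and $(u,y,t)\in N\cap\gamma_kN$. Then $|u-y|\leq0.05$ and $|u+y|\leq0.05$, so $|y|\leq0.05$. By the first condition, both $t-\frac12$ and $t-\frac12-k$ have absolute value in $(0.5,0.65]$. Two such numbers differ by less than $0.15$ or by more than $1$. But they differ by exactly $1$, a contradiction.

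Finally, a point of $\gamma N$ fixed by $a$ or $b$ would lie in two different translates.
\end{proof}

\subsection{The twist}
Regard $\Sp^3$ as the group of unit quaternions. By Theorem \ref{thm:IMW}, there is a smooth map $q:\Delta\to\Sp^3$, equal to $1$ near $\partial\Delta$, which represents a non-zero element of $\pi_p(\Sp^3)$. For $p=3$ we take $q$ of degree one. Define $R:\Delta\to\mathrm{SO}(j+1)$ by
$$R(v,s)\,\omega=\begin{cases}q(v,s)\,\omega\,q(v,s)^{-1}&\text{if }j=2,\\ q(v,s)\,\omega&\text{if }j=3,\end{cases}$$
where $\Sp^2$ is the sphere of imaginary unit quaternions. The map $(v,s)\mapsto R(v,s)(-n)$ is $q$ followed by a Hopf fibration if $j=2$, and by a diffeomorphism if $j=3$. Its class $\theta\in\pi_p(\Sp^j)$ is therefore non-zero.

Let $T$ be the diffeomorphism of $\Sp^d$ which is the identity off $N$ and satisfies
$$T\big(\Phi(v,s,\omega)\big)=\Phi\big(v,s,R(v,s)\omega\big).$$
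By Lemma \ref{lem:disjoint} we can define
\begin{equation}\label{eq:f}
f=\gamma T\gamma^{-1}\ \text{ on }\gamma N\quad(\gamma\in\Gamma),\qquad f=\mathrm{Id}\ \text{ elsewhere.}
\end{equation}

\begin{prop}\label{prop:twist}
The map $f$ is an orientation-preserving bi-Lipschitz homeomorphism of $\Sp^d$, and a diffeomorphism of $\Omega$. It commutes with $\Gamma$, fixes $\partial P\cup\partial Q$ pointwise, and satisfies $\lambda(f)=\pm\theta\neq0$.
\end{prop}

\begin{proof}
The translates of $N$ are locally finite in $\Omega$. So $f$ is a diffeomorphism of $\Omega=\R^d\setminus\{0\}$, and it commutes with $\Gamma$ by construction. Since it commutes with the dilation $ba$, the derivatives of $f$ and $f^{-1}$ are bounded. Hence $f$ is bi-Lipschitz on $\R^d$ for the Euclidean metric. It also commutes with $a$, a spherical isometry exchanging $0$ and $\infty$, so it is bi-Lipschitz on $\Sp^d$. It is the identity on an open set containing $\partial P\cup\partial Q$, so it preserves the orientation.

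We now compute $\lambda(f)$. By \eqref{eq:shell}, the only translates of $N$ which meet $\{t=0\}$ are $N$ and $aN$, and $aN\subset\{t<1\}$. Thus $\pi\circ f$ sends $D\setminus\operatorname{int}N$ into $\Sp^j_-$.

By \eqref{eq:tube}, the point $\Phi(v,s,\omega)$ lies in $D$ exactly when $\omega=\omega(s)$, where
$$\omega(s)=\frac{1}{\frac35+s}\Big(\sqrt{\big(\tfrac35+s\big)^2-\tfrac14},\,0,\dots,0,\,-\tfrac12\Big)\in\Sp^j_-.$$
So $D\cap N$ is a smooth $p$-disc parametrized by $\Delta$. By (H), $\pm\lambda(f)$ is the class of the map $g_1$ in the family
$$g_\tau(v,s)=\frac{(\frac35+s)R(v,s)\omega(s)-\frac\tau2n}{\big|(\frac35+s)R(v,s)\omega(s)-\frac\tau2n\big|},\qquad0\leq\tau\leq1.$$
The denominator does not vanish, because $\frac35+s>\frac12$. On $\partial\Delta$ we have $R=\mathrm{Id}$, so $g_\tau(\partial\Delta)\subset\Sp^j_-$. Hence $[g_1]=[g_0]$, where $g_0(v,s)=R(v,s)\omega(s)$. Contracting $\omega(s)$ to $-n$ inside $\Sp^j_-$ gives $[g_0]=\theta$.
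\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dihedral} for $d\geq5$]
Combine Propositions \ref{prop:obstruction} and \ref{prop:twist}. Take $j=2$ in general, and $j=3$ to obtain (ii).
\end{proof}

\begin{remark}\label{rem:sharp}
The example has the following further features.
\begin{enumerate}
\item Neither involution is an obstacle by itself: the radial extension of $f$ from a point of $P\cap\Hy$ commutes with $a$, and similarly for $b$. The subgroup $\langle ba\rangle$, of index two, is not an obstacle either. Indeed $f\times\mathrm{Id}$ is a bi-Lipschitz extension to the upper half-space which commutes with it.
\item The class $\lambda$ is constant along paths of homeomorphisms commuting with $\Gamma$. So $f$ is not the time-one map of a flow of $\Gamma$-invariant vector fields, to which one could have applied $L_0$.
\item The metric of $\Omega$ is conformal to $|dw|^2+L^2dt^2$, and $T$ does not depend on $L$ in these coordinates. For $L\geq1$ the linear dilatation of $f$ is thus $O(L^2)$. On maps of linear dilatation at most $H$, any extension operator therefore has an error in naturality of order at least $\sqrt H$ as $H\to\infty$.
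\end{enumerate}
\end{remark}

\subsection{Non-elementary groups}
\begin{proof}[Proof of Theorem \ref{thm:free}]
Choose an open round ball $B\subset\Omega\cap\{x_p<0,\ 0<t<1\}$. Its $\Gamma$-translates are pairwise disjoint. The $\Gamma$-invariant set $C=\Sp^d\setminus\Gamma B$ contains $N$, $D$ and $\partial Q$.

Some closed round ball in the domain of discontinuity of $\Gamma_0$ has pairwise disjoint $\Gamma_0$-translates. After conjugating $\Gamma_0$, we may assume that this ball is $\Sp^d\setminus B$. Then $h(\Sp^d\setminus B)\subset B$ for every $h\in\Gamma_0\setminus\{1\}$.

Consider a word $g_0h_1g_1\cdots h_kg_k$ with $k\geq1$, $g_i\in\Gamma$, $h_i\in\Gamma_0\setminus\{1\}$, and $g_i\neq1$ for $0<i<k$. It sends $C$ into $g_0B$, which is disjoint from $C$. Together with Lemma \ref{lem:disjoint}, this shows that $\Gamma'=\langle\Gamma,\Gamma_0\rangle$ is the free product, and that the sets $\gamma N$, $\gamma\in\Gamma'$, are pairwise disjoint. In particular $\Gamma'$ is discrete.

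Define $f'$ by \eqref{eq:f} with $\Gamma'$ in place of $\Gamma$. It commutes with $\Gamma'$. It is a pointwise limit of finite products of the maps $\gamma T\gamma^{-1}$. These maps have disjoint supports, so the products have the same dilatation as $T$. They also fix $\partial P$ pointwise. By (Q1), $f'$ is a quasiconformal homeomorphism. It agrees with $f$ on $C$, so $\lambda(f')=\lambda(f)\neq0$, and Proposition \ref{prop:obstruction} applies.
\end{proof}

\section{The four-dimensional sphere}\label{sec:four}
In this section $d=4$ and $p=j=2$, so that $\lambda(f)\in\pi_2(\Sp^2)=\Z$. The tube \eqref{eq:tube} is no longer available. In its place we use the following theorem.

\begin{theorem}[Freedman; see {\cite[Theorem 7.1A]{FQ}}]\label{thm:FQ}
Let $Z$ be a compact $5$-dimensional $s$-cobordism from a $4$-manifold $X$, with a product structure over $\partial X$. If $\pi_1(X)$ is virtually cyclic, then this product structure extends to a homeomorphism $X\times[0,1]\to Z$ which is the identity on $X\times\{0\}$.
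\end{theorem}

\subsection{The free part of the action}
Let
$$\widetilde X=\Omega\setminus\bigcup_{k\in\Z}\{|z-kn|<1/4\}.$$
This is $\Sp^3\times\R$ with tubular neighbourhoods of the circles $\{z=kn\}$ removed, so it is simply connected. The group $\Gamma$ acts freely on it, and $X=\widetilde X/\Gamma$ is a compact $4$-manifold with fundamental group $\Gamma$.

The $k$-th boundary component of $\widetilde X$ is $\Sp^1\times\Sp^2$. Let $m_k\in H_2(\widetilde X)$ be the class of its $\Sp^2$ factor. The group $\Gamma$ permutes the classes $\pm m_k$ and preserves the parity of $k$. The stabilizer of the component of index $0$ is $\{1,a\}$, and $am_1=\pm m_{-1}$. The set $D'=D\cap\widetilde X$ is a properly embedded disc, and
\begin{equation}\label{eq:mk}
D'\cdot m_k=\begin{cases}\pm1&\text{if }k=0,\\0&\text{otherwise,}\end{cases}\qquad\quad
\pi_*m_k=\begin{cases}\pm1&\text{if }k=1,\\0&\text{otherwise.}\end{cases}
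\end{equation}

Choose a ball in the interior of $X$ which misses the image of $D'$, and an unknotted circle $c$ in this ball. Surgery on $c$, with the trivial framing, produces $M=X\#(\Sp^2\times\Sp^2)$. In one lift of the new summand to the universal cover $\widetilde M$, let $\alpha$ be the class of the belt sphere and $\beta$ the class of the other factor. For $g,g'\in\Gamma$, the number $g\alpha\cdot g'\beta$ is $\pm1$ if $g=g'$ and $0$ otherwise. The classes $g\alpha$ and $g\beta$ have intersection zero with $D'$ and with every $m_k$.

Call a diffeomorphism of $\widetilde M$ \emph{admissible} if it commutes with $\Gamma$ and is the identity on the boundary. Such a map $\phi$ fixes each $m_k$ and preserves intersection numbers. We write $\phi D'=D'+\eta$ when the cycle $\phi(D')-D'$ represents $\eta\in H_2(\widetilde M)$. Put $\Lambda=\Z[\Gamma]$.

\subsection{A stable diffeomorphism}
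\begin{lemma}\label{lem:push}
For $k=0,1$ there are an admissible diffeomorphism $\phi_k$ and an element $\kappa_k\in\Lambda$ such that
$$\phi_k\alpha=\alpha,\qquad\phi_k\beta=\beta+4m_k,\qquad\phi_kD'=D'+\kappa_k\alpha.$$
Moreover $\kappa_0=\pm4\pm4a$ and $\kappa_1=0$.
\end{lemma}

\begin{proof}
Since $m_k$ is spherical, there is a loop of maps $\Sp^1\to\operatorname{int}X$, based at $c$, which lifts to a loop in $\widetilde X$ sweeping out a torus of class $m_k$. By general position we may take it to be a loop of embeddings. Run this loop twice. As $\pi_1(\mathrm{SO}(3))=\Z/2$, the framing of $c$ returns to itself. By isotopy extension we obtain an isotopy of $X$, fixed on $\partial X$, which ends at a map equal to the identity on a tubular neighbourhood of $c$. This map induces an admissible diffeomorphism $\phi$ with $\phi\alpha=\alpha$.

Let $G$ be the complement in $\widetilde X$ of the lifts of the tubular neighbourhood. The kernel of $H_2(G)\to H_2(\widetilde X)$ is $\Lambda\alpha$. The cycle $\phi(D')-D'$ lies in $G$, and the isotopy shows that it bounds in $\widetilde X$. The sphere $\beta$ is the union of a disc in $G$ and a disc fixed by $\phi$. The isotopy changes the first disc by the class swept out by its boundary. After reversing the loop if necessary, we get
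$$\phi D'\in D'+\Lambda\alpha,\qquad\phi\beta=\beta+2m_k+\mu\alpha\quad\text{for some }\mu\in\Lambda.$$

We now remove $\mu$. The product of reflections in the two factors of $\Sp^2\times\Sp^2$ preserves the orientation, so it is isotopic to a map which is the identity on a ball. This gives an admissible $\sigma$ which fixes $D'$ and sends $\alpha,\beta$ to $-\alpha,-\beta$. Put $\phi_k=\phi\sigma\phi^{-1}\sigma^{-1}$. It fixes $\alpha$, it sends $D'$ into $D'+\Lambda\alpha$, and its four factors act on $\beta$ by
$$\beta\mapsto-\beta\mapsto-\beta+2m_k+\mu\alpha\mapsto\beta+2m_k-\mu\alpha\mapsto\beta+4m_k.$$

Finally, write $\kappa_k=\sum_g\kappa_{k,g}\,g$. For every $g\in\Gamma$,
$$0=D'\cdot g\beta=(D'+\kappa_k\alpha)\cdot(g\beta+4gm_k)=4\,D'\cdot gm_k\pm\kappa_{k,g}.$$
The values of $\kappa_0$ and $\kappa_1$ follow from \eqref{eq:mk}.
\end{proof}

\begin{lemma}\label{lem:psi}
There is an admissible diffeomorphism $\psi$ with
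$$\psi\alpha=\alpha,\qquad\psi\beta=\beta,\qquad\psi D'=D'+\eta,\qquad\eta=\pm16m_1\pm16m_{-1}.$$
\end{lemma}

\begin{proof}
The exchange of the two factors of $\Sp^2\times\Sp^2$ also preserves the orientation. It gives an admissible map which fixes $D'$ and exchanges $\alpha$ and $\beta$. Conjugating $\phi_1$ by it, we obtain an admissible $\chi$ with
$$\chi\alpha=\alpha+4m_1,\qquad\chi\beta=\beta,\qquad\chi D'=D'.$$
Put $\psi=\phi_0^{-1}\chi\phi_0\chi^{-1}$. It fixes $\alpha$ and $\beta$, because $\phi_0$ and $\chi$ only add to them classes which both maps fix. Its four factors act on $D'$ by
$$D'\mapsto D'\mapsto D'+\kappa_0\alpha\mapsto D'+\kappa_0\alpha+4\kappa_0m_1\mapsto D'+4\kappa_0m_1.\qedhere$$
\end{proof}

\subsection{Removing the summand}
\begin{proof}[Proof of Theorem \ref{thm:dihedral} for $d=4$]
Let $Z_0$ be the cobordism from $X$ to $M$ given by a $2$-handle attached along $c$. Let $Z_1$ be the cobordism from $M$ to $X$ given by a $3$-handle attached along the sphere $\beta$. Glue $Z_0$ to $Z_1$ by the diffeomorphism of $M$ induced by $\psi$, and call the result $Z$. It is a product over $\partial X$.

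Seen from either end, $Z$ has one trivially attached $2$-handle and one $3$-handle. So both ends induce isomorphisms of fundamental groups. The attaching sphere of the $3$-handle has class $\psi^{-1}\beta=\beta$, and the belt sphere of the $2$-handle has class $\alpha$. The handle chain complex of the universal cover $\widetilde Z$, relative to its lower end, is therefore $\Lambda\xrightarrow{\pm1}\Lambda$. Thus $Z$ is an $s$-cobordism.

By Theorem \ref{thm:FQ}, $Z$ is a topological product. Lifting the product structure to $\widetilde Z$, we obtain a homeomorphism $f$ from the lower copy of $\widetilde X$ to the upper one. It commutes with $\Gamma$ and is the identity on the boundary.

The product structure gives a homology in $\widetilde Z$ from the lower copy of $D'$ to $f(D')$ in the upper end. Passing through $Z_0$, $\psi$ and $Z_1$ gives a homology from the same disc to $D'+\eta$ in the upper end. In both homologies the boundary circle sweeps out the annulus $\partial D'\times[0,1]$. Since the upper end is a deformation retract of $\widetilde Z$, we conclude that
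$$[f(D')-D']=\eta\quad\text{in }H_2(\widetilde X).$$

Extend $f$ by the identity to $\Omega$. It commutes with the dilation $ba$, so it extends to a homeomorphism of $\Sp^4$ fixing $0$ and $\infty$. This homeomorphism commutes with $\Gamma$ and preserves the orientation. As $\pi(D)\subset\Sp^2_-$, formula \eqref{eq:mk} gives
$$\lambda(f)=\pm\pi_*\eta=\pm16.$$
Proposition \ref{prop:obstruction} completes the proof.
\end{proof}

\section{A quasiconformal group which does not extend}\label{sec:group}
In this last section we take $d=5$, $j=2$, $p=3$, and $f$ is the map \eqref{eq:f}. Its linking class is a generator of $\pi_3(\Sp^2)$.

\subsection{The action}
Write $\Sp^6=\R^6\cup\{\infty\}$ as the union of the closed lower and upper half-spaces $\Hb_-$ and $\Hb_+$. The group $\Gamma$ acts isometrically on both, and we denote by $P_\pm,Q_\pm\subset\Hb_\pm$ the fixed sets of $a$ and $b$. Let $F=f\times\mathrm{Id}$ on $\Hb_+$. For $\gamma\in\Gamma$, put
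$$\widehat\gamma=\gamma\ \text{ on }\Hb_-,\qquad\widehat\gamma=F\gamma F^{-1}\ \text{ on }\Hb_+.$$
The two formulas agree on $\Sp^5$, because $f$ commutes with $\Gamma$. Since $F$ is bi-Lipschitz, (Q2) shows that this action is uniformly quasiconformal. The element $\widehat b\,\widehat a$ is the dilation of $\R^6$ by $e^{2L}$.

The fixed sets of $\widehat a$ and $\widehat b$ are the disjoint topological $3$-spheres
$$\widehat P=P_-\cup F(P_+),\qquad\widehat Q=Q_-\cup F(Q_+).$$
Put $\widehat Y=\Sp^6\setminus\widehat Q$.

\begin{lemma}\label{lem:hopf}
The space $\widehat Y$ is homotopy equivalent to $\Sp^2$, and the inclusion $\widehat P\to\widehat Y$ has Hopf invariant $\pm1$.
\end{lemma}

\begin{proof}
The two halves $\Hb_-\setminus Q_-$ and $F(\Hb_+\setminus Q_+)$ of $\widehat Y$ deformation retract onto their intersection $Y$, and $\pi:Y\to\Sp^2$ is a homotopy equivalence. Inside the half-ball $W$, the disc $P$ is homotopic to $D$ relative to $\partial P$. So the inclusion of $\widehat P$ is homotopic to the map from the double of $D$ to $Y$ given by the inclusion on one half and by $f$ on the other. By (H), its composition with $\pi$ has class $\pm\lambda(f)$.
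\end{proof}

\subsection{Proof of Theorem \ref{thm:group}}
We use \v Cech cohomology with coefficients in $\Z/2$. Suppose that the action extends to an action by homeomorphisms of the closed ball $\mathbb B=\mathbb B^7$. Let $X_a$ and $X_b$ be the fixed sets of the two involutions. By Smith's theorem \cite[Theorem III.7.11]{Bre}, each has the cohomology of a point.

Assume for a contradiction that $X_a\cap X_b=\emptyset$. The set $U=\mathbb B\setminus X_b$ is a manifold with boundary $\widehat Y$, and it contains $X_a$. By Lefschetz duality,
$$H_k(U,\widehat Y;\Z/2)\cong H^{7-k}_c(U)\cong H^{7-k}(\mathbb B,X_b)=0$$
for all $k$. So restriction is an isomorphism from $H^*(U)$ to $H^*(\widehat Y)\cong H^*(\Sp^2)$. Since $X_a$ is acyclic, it follows that
$$H^2(U,X_a)\cong H^2(U)\cong\Z/2,\qquad H^4(U,X_a)=0.$$
The generator of $H^2(U,X_a)$ thus has square zero. It restricts to the generator of $H^2(\widehat Y,\widehat P)\cong H^2(\widehat Y)$. The square of the latter class is the Hopf invariant of $\widehat P\to\widehat Y$ modulo $2$, which is non-zero by Lemma \ref{lem:hopf}. This is a contradiction.

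Hence the two involutions have a common fixed point. It lies in the open ball, because $\widehat P\cap\widehat Q=\emptyset$. If the extended action were uniformly quasiconformal, then by (Q3) the powers of $\widehat b\,\widehat a$ would be equicontinuous on $\Sp^6$. This is false for a dilation. \qed

\begin{remark}
We do not settle whether quasiconformal maps of $\Sp^3$ or $\Sp^4$ have a conformally natural extension; the homeomorphism of Section \ref{sec:four} is not claimed to be quasiconformal. We also leave open the case of general homeomorphisms of $\Sp^2$ and $\Sp^3$. Finally, our obstruction uses torsion, and it says nothing about the equivariant extension problem for torsion-free groups.
\end{remark}

\end{document}
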